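\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmintro}{Theorem}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[tm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Cohomological invariants of curves of every genus}
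\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli stack $\M_g$ of smooth curves has a non-constant cohomological invariant with coefficients in $\Z/2$, for every $g\geq 2$ and over every field of characteristic $\neq 2$. The invariant is extracted from the trace form of the odd theta characteristics and has degree at most $g-1$.

We also show that the number of independent invariants tends to infinity with the genus. Over $\C$, the loci of real curves with a given number of ovals define at least $\lfloor (g+1)/3\rfloor$ independent invariants of degree $3g-3$. These are detected by counting real curves near a totally degenerate stable curve. For principally polarized abelian varieties of dimension $g$ over an algebraically closed field of characteristic $\neq 2$, the space of invariants has dimension at least $g+2$.
\end{abstract}

\maketitle

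\section{Introduction}

\subsection{Background}
An elliptic curve over a field $F$ of characteristic $\neq 2$ has a discriminant, well defined up to twelfth powers. Its square class is an element of $H^1(F,\Z/2)$ that depends only on the curve and commutes with extension of $F$. A curve of genus $2$ carries more classes of this kind. Its six Weierstrass points form an \'etale algebra, and the Stiefel--Whitney classes of the trace form give elements of $H^r(F,\Z/2)$ for $r=1,2,3$. Such rules are called \emph{cohomological invariants}. The theory for torsors under an algebraic group is developed in~\cite{GMS}, and Pirisi~\cite{Pirisi} extended it to algebraic stacks.

For moduli of curves, most of what is known concerns special curves or low genus. Elliptic curves are treated in~\cite{Pirisi}, and hyperelliptic curves in work of Pirisi and Di Lorenzo; see~\cite{DLP1,DLP2} and the references there. Di Lorenzo and Pirisi~\cite{DLP3} computed the Brauer group of $\M_3$. Di Lorenzo~\cite{DL} showed that level two structures give independent invariants of degrees $0,2,3,4,6$ on $\M_3$ and on the stack $\A_3$ of principally polarized abelian threefolds.

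In higher genus, the basic question is whether there is anything to find. The computations above use explicit parametrizations, and $\M_g$ is not unirational for large $g$~\cite{HM}. The class of an algebraic cycle of positive codimension vanishes over every field, so tautological classes give nothing. Over $\C$ and for $g\geq 4$, there are no invariants of degree $1$ because the mapping class group is perfect, and none of degree $2$ because the Brauer group vanishes~\cite{FP,DLP2}.

Two earlier constructions are close to ours. Jaramillo Puentes and Pirisi~\cite{JP} take Stiefel--Whitney classes of the \'etale algebras of theta characteristics and detect them with real curves. These classes do not survive over $\C$ when $g\geq 4$; see Example~\ref{ex:genus4}. In another direction, Looijenga~\cite{Looijenga} and Chan, Galatius and Payne~\cite{CGP} found rational classes of top weight in $H^{3g-3}(\M_g)$ for $g=3,6,10$. Such classes give invariants by the argument of Proposition~\ref{pr:generic}. To our knowledge, it has remained open whether $\M_g$ has a non-constant invariant over $\C$ for every $g$, or even for infinitely many $g$. We show that it does, and that the number of invariants is unbounded.

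\subsection{Statement of results}
Let $k$ be a field of characteristic $\neq 2$. For a stack $\X$ over $k$, write $\Inv^r(\X)$ for the $\F_2$-vector space of cohomological invariants of degree $r$ with coefficients in $\Z/2$, and $\Inv^*(\X)$ for the direct sum over $r$. See Definition~\ref{df:inv}.

\subsubsection{Existence}

\begin{thmintro}\label{thm:exist}
For every $g\geq 2$, the stack $\M_g$ over $k$ has a non-constant cohomological invariant of some degree $r$ with $1\leq r\leq g-1$.
\end{thmintro}

The invariant is the leading term of the trace form of the odd theta characteristics with respect to the powers of the fundamental ideal of the Witt ring. The proof of Theorem~\ref{thm:exist} occupies Section~\ref{sec:theta}.

\subsubsection{Growth with the genus}
Take $k=\C$ and $g\geq 3$. A real curve is a complex curve with an antiholomorphic involution, and its ovals are the circles of fixed points. The real curves with $b$ ovals form a cycle of half the dimension of $\M_g(\C)$. In Section~\ref{ssec:classes} we define its Poincar\'e dual $c_b\in H^{3g-3}(\M_g,\Z/2)$. Although $c_b$ is constructed transcendentally, it is a class in \'etale cohomology, so it can be evaluated on a curve over any extension of $\C$.

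\begin{thmintro}\label{thm:growth}
Let $k=\C$ and $g\geq 3$. The classes $c_1,\ldots,c_{g+1}$ span a subspace of $\Inv^{3g-3}(\M_g)$ of dimension at least $\lfloor (g+1)/3\rfloor$. The invariant defined by $c_{g+1}$ is non-zero.
\end{thmintro}

\subsubsection{Enumerative meaning}
Theorem~\ref{thm:growth} rests on a count of real curves. Let $\Gamma$ be a connected trivalent graph without loops, with first Betti number $g$. It is dual to a pants decomposition of a surface of genus $g$. The Dehn twists about the $3g-3$ curves of the decomposition commute, so they define a class
\[
[\Gamma]\in H_{3g-3}(\Mod_g,\Z/2)
\]
in the homology of the mapping class group. There are $2^{3g-3}$ ways to thicken $\Gamma$ to a surface with boundary, orientable or not. We call these \emph{gluings}; see Definition~\ref{df:gluing}.

\begin{thmintro}\label{thm:count}
For $g\geq 3$, the number $\langle c_b,[\Gamma]\rangle\in\Z/2$ is the parity of the number of gluings of $\Gamma$ with $b$ boundary circles. The classes $[\Gamma]$ span a subspace of $H_{3g-3}(\Mod_g,\Z/2)$ of dimension at least $\lfloor (g+1)/3\rfloor$.
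\end{thmintro}

Theorems~\ref{thm:growth} and~\ref{thm:count} are proved in Section~\ref{ssec:proofs}.

\subsubsection{Abelian varieties}
Trace forms also extend the genus $3$ lower bound of~\cite{DL} to abelian varieties of every dimension.

\begin{thmintro}\label{thm:Ag}
Let $k$ be algebraically closed and $g\geq 2$. Then $\dim\Inv^*(\A_g)\geq g+2$. The same bound holds for the classifying stack of the finite group $\Sp_{2g}(\F_2)$.
\end{thmintro}

This is proved in Section~\ref{sec:abelian}. Our results on invariants are lower bounds. We do not compute $\Inv^*(\M_g)$, we do not determine the exact degree in Theorem~\ref{thm:exist} for $g\geq 5$, and we do not treat coefficients of odd order.

\subsection{Outline}
Section~\ref{sec:trace} explains how trace forms of finite \'etale covers give cohomological invariants. Section~\ref{sec:theta} applies this to theta characteristics. Section~\ref{sec:graphs} is combinatorial and counts gluings modulo $2$. Section~\ref{sec:real} constructs the classes $c_b$ and compares them with these counts. Section~\ref{sec:abelian} treats abelian varieties, and Section~\ref{sec:examples} contains examples in low genus.

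\section{Invariants and trace forms}\label{sec:trace}

\subsection{Cohomological invariants}
For a field $F\supset k$, write $H^r(F)=H^r(F,\Z/2)$, and write $(a)\in H^1(F)$ for the class of $a\in F^*$. Let $R\supset k$ be a henselian discrete valuation ring with fraction field $K$ and residue field $\kappa$. There is a natural map
\[
j:H^r(\kappa)\cong H^r_{\text{\'et}}(R,\Z/2)\to H^r(K).
\]

\begin{df}[\cite{Pirisi}]\label{df:inv}
Let $\X$ be an algebraic stack over $k$. A \emph{cohomological invariant} of degree $r$ assigns a class $\alpha(x)\in H^r(F)$ to each field $F\supset k$ and each isomorphism class of objects $x\in\X(F)$. The assignment is required to commute with field extensions, and to satisfy $\alpha(x_K)=j(\alpha(x_\kappa))$ for every $R$ as above and every $x\in\X(R)$. The invariant is \emph{constant} if it is pulled back from $H^r(k)$.
\end{df}

For example, each class in $H^r_{\text{\'et}}(\X,\Z/2)$ defines an invariant by pullback.

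\subsection{Leading terms}
Let $W(F)$ be the Witt ring and $I(F)$ the ideal of forms of even rank. The group $I^r(F)$ is generated by the Pfister forms $\pf{a_1,\ldots,a_r}=\bigotimes_i\langle 1,-a_i\rangle$. We use two theorems. By Arason and Pfister, $\bigcap_r I^r(F)=0$; see~\cite[Chapter X]{Lam}. By the Milnor conjectures~\cite{Voevodsky,OVV}, there is an isomorphism
\[
e_r:I^r(F)/I^{r+1}(F)\to H^r(F),\qquad \pf{a_1,\ldots,a_r}\mapsto (a_1)\cdots(a_r).
\]

Let $\Y\to\X$ be a representable finite \'etale map. Its fiber over $x\in\X(F)$ is the spectrum of an \'etale $F$-algebra $E$. Let $\tau_\Y(x)\in W(F)$ be the class of the form $(u,v)\mapsto\Tr_{E/F}(uv)$.

\begin{df}
Let $\cT(\X)$ be the group of integer linear combinations of the assignments $x\mapsto\tau_\Y(x)$. Let $\cT^r(\X)$ be the subgroup of those $w$ with $w(x)\in I^r(F)$ for all $F$ and all $x\in\X(F)$.
\end{df}

The following passage from Witt invariants to cohomological invariants is familiar for torsors; compare~\cite{GMS}.

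\begin{pr}\label{pr:leading}
We have $\bigcap_r\cT^r(\X)=0$, and $w\mapsto e_r\circ w$ defines an injection
\[
\cT^r(\X)/\cT^{r+1}(\X)\to\Inv^r(\X).
\]
If $k$ is algebraically closed, then $\cT(\X)$ is an $\F_2$-vector space. If it contains $d$ independent elements, then $\dim\Inv^*(\X)\geq d$.
\end{pr}

\begin{proof}
The first claim is the theorem of Arason and Pfister. For $w\in\cT^r(\X)$, the assignment $e_r\circ w$ commutes with field extensions, and it vanishes exactly when $w\in\cT^{r+1}(\X)$.

Let $R$ be a henselian discrete valuation ring as above. There is a homomorphism $\iota:W(\kappa)\cong W(R)\to W(K)$ sending $\langle\bar u\rangle$ to $\langle u\rangle$ for $u\in R^*$. Checking on Pfister forms shows that $e_r\circ\iota=j\circ e_r$ on $I^r(\kappa)$. The trace form of a finite \'etale $R$-algebra is non-degenerate over $R$, so $w(x_K)=\iota(w(x_\kappa))$ for $x\in\X(R)$. Thus $e_r\circ w$ is an invariant.

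If $k$ is algebraically closed, then $-1$ is a square in $F$, so $2W(F)=0$. A subspace of $\cT(\X)$ of dimension $d$ inherits a separated filtration, whose graded pieces inject into the spaces $\Inv^r(\X)$.
\end{proof}

\subsection{Multiquadratic extensions}
Let $U$ be an elementary abelian $2$-group and $\Omega$ a finite $U$-set. For a homomorphism $\chi:U\to\Z/2$, let $m_\chi(\Omega)$ be the number of orbits whose stabilizer is contained in $\ker\chi$.

\begin{lm}\label{lm:multiquadratic}
Let $k$ be algebraically closed. Let $K$ be $k(t_1,\ldots,t_m)$ or a field of Laurent series over it, and let $U$ be the Galois group of $K(\sqrt{t_1},\ldots,\sqrt{t_m})/K$. Let $a_\chi$ be the squarefree monomial in the $t_i$ corresponding to $\chi$ under Kummer theory. The trace form of the \'etale algebra associated with $\Omega$ is
\[
\sum_\chi m_\chi(\Omega)\,\langle a_\chi\rangle.
\]
The classes $\langle a_\chi\rangle\in W(K)$ are linearly independent over $\F_2$.
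\end{lm}

\begin{proof}
An orbit with stabilizer $U'$ corresponds to a field with basis $\sqrt{a_\chi}$, where $\chi$ runs over the characters vanishing on $U'$. This basis is orthogonal for the trace form, and $\Tr(a_\chi)=[U:U']\,a_\chi$. The index is a square in $k$, which proves the formula.

By repeated use of Springer's theorem on discretely valued fields~\cite[Chapter VI]{Lam}, the orthogonal sum of all the $\langle a_\chi\rangle$ is anisotropic. So every non-empty partial sum is non-zero in $W(K)$.
\end{proof}

\section{Theta characteristics}\label{sec:theta}

Let $V$ be a symplectic space of dimension $2g$ over $\F_2$. A \emph{refinement} is a function $q:V\to\F_2$ with $q(u+v)=q(u)+q(v)+\langle u,v\rangle$. It is \emph{odd} if $\sum_iq(e_i)q(f_i)=1$ for one, and hence every, symplectic basis $e_i,f_i$.

For a curve with Jacobian $J$, the odd refinements of the Weil pairing on $J[2]$ correspond to the odd theta characteristics~\cite{Mumford71}. They form a finite \'etale cover $\Y\to\M_g$ of degree $2^{g-1}(2^g-1)$. Put
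\[
w=\tau_\Y-2^{g-1}(2^g-1)\langle 1\rangle\in\cT^1(\M_g).
\]

\begin{pr}\label{pr:theta}
Let $K=\bar k(t_1,\ldots,t_g)$, and let $C$ be the curve of genus $g$ over $K$ given by $y^2=x\prod_{i=1}^g(x^2-t_i)$. Then
\[
w(C)=\sum_{i=1}^g\pf{t_1,\ldots,\widehat{t_i},\ldots,t_g}.
\]
This class does not lie in $I^g(K)$.
\end{pr}

\begin{proof}
The $2g$ divisor classes $v_i^\pm=[(\pm\sqrt{t_i},0)]-[\infty]$ form a basis of $J[2]$, and any two distinct ones have Weil pairing $1$. The vectors $e_i=v_i^++v_i^-$ are independent and pairwise orthogonal. Extend them to a symplectic basis $e_i,f_i$.

The automorphism changing the sign of $\sqrt{t_i}$ acts on $J[2]$ by $v\mapsto v+\langle v,e_i\rangle e_i$, as one checks on the $v_j^\pm$. So it sends $f_i$ to $f_i+e_i$ and fixes the rest of the symplectic basis. A refinement $q$ is determined by its values on this basis, which are arbitrary, and
\[
q(f_i+e_i)=q(f_i)+q(e_i)+1.
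\]
Thus the $i$th automorphism changes $q(f_i)$ when $q(e_i)=0$, and fixes $q$ otherwise.

Let $S=\{i:q(e_i)=0\}$. The orbit of $q$ corresponds to the field $K(\sqrt{t_i}:i\in S)$, whose trace form is $\bigotimes_{i\in S}\langle 1,t_i\rangle$ by Lemma~\ref{lm:multiquadratic}. The orbits with a given $S$ are indexed by the values $q(f_i)$ for $i\notin S$, and $q$ is odd exactly when these values have sum $1$. So there are $2^{g-|S|-1}$ odd orbits if $|S|<g$, and none if $|S|=g$. Since $2W(K)=0$ and $-1$ is a square, the formula follows.

Finally, $e_{g-1}(w(C))=\sum_i\prod_{j\neq i}(t_j)$. Taking residues successively at $t_1=0,\ldots,t_{g-1}=0$ sends the term $i=g$ to $1$ and the other terms to $0$. So this class is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $r$ be maximal with $w\in\cT^r(\M_g)$. Proposition~\ref{pr:theta} gives $1\leq r\leq g-1$. By Proposition~\ref{pr:leading}, the invariant $\alpha=e_r\circ w$ is non-zero.

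Consider the curve $y^2=\prod_{i=1}^{2g+1}(x-x_i)$ over $F=k(x_1,\ldots,x_{2g+1})$. All of $J[2]$ is rational, so $w$ and $\alpha$ vanish on this curve. Since $H^r(k)\to H^r(F)$ is injective, a constant invariant vanishing on this curve is zero. Hence $\alpha$ is not constant.
\end{proof}

\section{Gluings of trivalent graphs}\label{sec:graphs}

\subsection{Definitions}
In this section and the next, a \emph{graph} is connected and trivalent and has no loops. Multiple edges are allowed. Its \emph{genus} is its first Betti number. A graph of genus $g$ has $2g-2$ vertices and $3g-3$ edges.

To each vertex $v$ associate a hexagon $H_v$. Its sides are called \emph{ports} and \emph{seams} alternately, and its three ports are labelled by the edges at $v$.

\begin{df}\label{df:gluing}
A \emph{gluing} $s$ of a graph $\Gamma$ chooses, for each edge, one of the two bijections between the endpoints of the two ports with that label. Identifying ports accordingly gives a compact surface. Its boundary is the union of the seams and consists of $b(s)$ circles. Set
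\[
P_\Gamma(N)=\sum_sN^{b(s)}\in\F_2[N].
\]
\end{df}

This is the reduction modulo $2$ of the $\mathfrak{so}_N$ weight system~\cite{BN95}. The relation of such polynomials to edge colorings and to planarity goes back to Penrose~\cite{Penrose} and Bar-Natan~\cite{BN97}, and their behavior under insertion at a vertex is part of Vogel's theory~\cite{Vogel}. We prove the statements we need directly.

\begin{ex}\label{ex:theta}
Let $\theta$ be the graph with two vertices. One of its gluings has three boundary circles, three have two, and four have one. So $P_\theta=N^3+N^2$.
\end{ex}

\begin{lm}\label{lm:planar}
If $\Gamma$ is a simple $3$-connected planar graph of genus $g$, then $P_\Gamma$ has degree $g+1$.
\end{lm}

\begin{proof}
Capping off the boundary circles of a gluing $s$ gives a cellular embedding of $\Gamma$ in a closed surface of Euler characteristic $1-g+b(s)$. Conversely, a cellular embedding determines a gluing by taking a regular neighborhood. So $b(s)\leq g+1$, and the gluings with $b(s)=g+1$ correspond to the embeddings of $\Gamma$ in the sphere, up to homeomorphisms of the sphere of either orientation. By Whitney's theorem~\cite{Whitney}, there is exactly one.
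\end{proof}

\subsection{Vertex sums}
Let $v$ and $v'$ be vertices of graphs $\Gamma$ and $\Gamma'$. A \emph{vertex sum} $\Gamma\#\Gamma'$ is obtained by deleting $v$ and $v'$ and joining the three loose edges of one graph to those of the other. Its genus is the sum of the two genera minus $2$. Note that $\Gamma\#\theta=\Gamma$.

\begin{lm}\label{lm:sum}
Given $(\Gamma,v)$, there is a polynomial $r_\Gamma\in\F_2[N]$ with the following properties.
\begin{enumerate}
\item For every vertex sum at $v$, we have $P_{\Gamma\#\Gamma'}=r_\Gamma P_{\Gamma'}$. In particular, $P_\Gamma=r_\Gamma P_\theta$.
\item The value $r_\Gamma(1)$ is the parity of the number of partitions of the edges of $\Gamma$ into three perfect matchings.
\end{enumerate}
\end{lm}

\begin{proof}
Discard $H_v$. A \emph{partial gluing} $p$ is a choice of bijection for each edge not incident to $v$. It leaves three ports $A_1,A_2,A_3$ open. The seams form $b(p)$ circles and three arcs, and the arcs match up the six endpoints of the $A_i$. Call $p$ \emph{good} if no arc joins the two endpoints of a single $A_i$. Let $r_\Gamma$ be the reduction modulo $2$ of
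\[
\tilde r(N)=\sum_{p\text{ good}}N^{b(p)}\in\Z[N].
\]

To prove (1), sort the gluings of $\Gamma\#\Gamma'$ according to the partial gluing $p$ that they induce. Suppose an arc of $p$ joins the endpoints of $A_i$. Changing the bijection at $A_i$ only reverses this arc, so it preserves the number of circles. Thus the gluings inducing $p$ cancel in pairs. If $p$ is good, the three arcs and the three open ports form a hexagon, which can take the place of $H_{v'}$. So the gluings inducing $p$ contribute $N^{b(p)}P_{\Gamma'}$.

To prove (2), count pairs consisting of a partial gluing and a coloring of the seams by $\{1,2,3\}$, subject to two conditions. The color must be constant on each circle and each arc, and the two seams adjacent to $A_i$ must carry the two colors different from $i$. These conditions force the partial gluing to be good. For a good partial gluing they determine the colors of the arcs and leave the colors of the circles free. So the number of pairs is $\tilde r(3)$, which reduces to $r_\Gamma(1)$.

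Now fix the coloring first. At each edge not incident to $v$, the number of compatible bijections is $0$, $1$ or $2$. It is $1$ exactly when the two ports see the same pair of distinct colors. So, modulo $2$, we count colorings in which every hexagon has seams of all three colors, corresponding ports miss the same color, and $A_i$ misses the color $i$. Color each edge by the missing color. This is a bijection with the proper $3$-colorings of the edges of $\Gamma$ that have prescribed colors at $v$, and these correspond to the partitions in (2).
\end{proof}

\begin{pr}\label{pr:independent}
For $g\geq 3$, there are $\lfloor (g+1)/3\rfloor$ graphs of genus $g$ whose polynomials $P_\Gamma$ are linearly independent and have degree $g+1$.
\end{pr}

\begin{proof}
Let $K_4$ and $Q_3$ be the graphs of the tetrahedron and the cube. They have genus $3$ and $5$. By Example~\ref{ex:theta}, Lemma~\ref{lm:planar} and Lemma~\ref{lm:sum}(1), the polynomials $r_{K_4}$ and $r_{Q_3}$ have degrees $1$ and $3$.

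The edges of $K_4$ have one partition into perfect matchings. So $r_{K_4}(1)=1$, and $r_{K_4}=N$.

The cube has nine perfect matchings. Three are classes of parallel edges. For each of the other six, the complement is an $8$-cycle, and one of its two perfect matchings is a parallel class. So every partition contains a parallel class. The complement of a parallel class consists of two squares, and it splits into two perfect matchings in two ways, one of which gives the remaining parallel classes. Hence there are $1+3=4$ partitions, and $r_{Q_3}(1)=0$.

For $0\leq j\leq (g-2)/3$, form $\Gamma_j$ from $\theta$ by successive vertex sums with $j$ copies of $Q_3$ and $g-2-3j$ copies of $K_4$. Then $\Gamma_j$ has genus $g$, and
\[
P_{\Gamma_j}=N^{g-3j}(N+1)\,r_{Q_3}^{\,j}.
\]
These polynomials have degree $g+1$. They have pairwise distinct orders of vanishing at $N=1$, so they are independent.
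\end{proof}

\section{Real curves}\label{sec:real}

In this section $k=\C$, $g\geq 3$ and $n=3g-3$. Homology and cohomology have coefficients in $\Z/2$. We refer to~\cite{FM,Buser} for Teichm\"uller theory and to~\cite{ACG} for stable curves.

\subsection{The classes}\label{ssec:classes}
Let $T$ be the Teichm\"uller space of a closed oriented surface of genus $g$. It is a contractible complex manifold of dimension $n$. The extended mapping class group $\Mod_g^\pm$ acts properly discontinuously on $T$, and the elements outside $\Mod_g$ act antiholomorphically. The stabilizer of a point $X\in T$ is the isometry group of the hyperbolic surface $X$.

The analytic stack associated with $\M_g$ is $[T/\Mod_g]$. The comparison theorem for \'etale cohomology therefore gives
\[
H^*_{\text{\'et}}(\M_g)\cong H^*(\Mod_g).
\]
Under this identification, pullback to the base of a family of curves is pullback along the monodromy.

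Let $\sigma\in\Mod_g^\pm\setminus\Mod_g$ be an involution. Its fixed locus $T^\sigma$ is a closed real submanifold of dimension $n$, and each $X\in T^\sigma$ is a real curve. The number of ovals is locally constant on $T^\sigma$. So
\[
R_b=\{(X,\sigma):X\in T^\sigma,\ \sigma\text{ has $b$ ovals on }X\}\subset\coprod_\sigma T^\sigma
\]
is a manifold of dimension $n$ with an action of $\Mod_g$. The projection $R_b\to T$ is equivariant. It is proper because only finitely many $\sigma$ have a fixed point in a given compact set.

To pass to the quotient, choose a torsion-free normal subgroup of finite index in $\Mod_g$, with quotient $G$. Choose an $(n+1)$-connected closed manifold $E$ with a free action of $G$, for instance a Stiefel manifold. Then $\Mod_g$ acts freely and properly on $T\times E$. The quotient $Y$ is a manifold with $H^n(Y)=H^n(\Mod_g)$.

\begin{df}
Let $c_b\in H^n(Y)=H^n_{\text{\'et}}(\M_g)$ be the Poincar\'e dual of the proper map of manifolds
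\[
(R_b\times E)/\Mod_g\to Y,
\]
which has codimension $n$.
\end{df}

\subsection{Counting real curves on a torus}
Let $\Gamma$ be a graph of genus $g$. Choose a pants decomposition with dual graph $\Gamma$, and write $\gamma_e$ for the curve corresponding to the edge $e$. The Dehn twists about the $\gamma_e$ define a homomorphism $\Z^n\to\Mod_g$. The class $[\Gamma]\in H_n(\Mod_g)$ is the image of the generator of $H_n(\Z^n)$.

\begin{pr}\label{pr:count}
The number $\langle c_b,[\Gamma]\rangle$ is the coefficient of $N^b$ in $P_\Gamma$.
\end{pr}

\begin{proof}
Choose pairwise distinct lengths $0<\ell_e<2\operatorname{arcsinh}1$. For $u\in\R^n$, let $X_u\in T$ be the surface with Fenchel--Nielsen lengths $\ell_e$ and twists $u_e$. We normalize the twists so that a full Dehn twist adds $1$ to $u_e$.

Each pair of pants contains three geodesic arcs, its \emph{seams}, which join its boundary circles perpendicularly and cut it into two congruent hexagons. On each boundary circle the two feet of the seams are antipodal. We choose the origin of the twists so that the feet on the two sides of $\gamma_e$ coincide when $u_e=0$.

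The map $u\mapsto X_u$ is a $\Z^n$-equivariant embedding $\R^n\to T$. Since $E$ is $n$-connected, there is also a smooth equivariant map $\R^n\to E$. Together they give a map $\R^n/\Z^n\to Y$ representing $[\Gamma]$. Its fiber product with the cycle defining $c_b$ is the set of pairs $(u,\sigma)$, where $u\in\R^n/\Z^n$ and $\sigma$ is an orientation-reversing isometric involution of $X_u$ with $b$ ovals. We determine these pairs and then check transversality.

By the collar theorem, distinct simple closed geodesics of length less than $2\operatorname{arcsinh}1$ are disjoint~\cite[Chapter 4]{Buser}. A pants decomposition is a maximal disjoint system, so the $\gamma_e$ are the only such geodesics on $X_u$. Their lengths are distinct, so $\sigma$ preserves each $\gamma_e$. Since $g\geq 3$, no two vertices of $\Gamma$ have the same three edges. Hence $\sigma$ preserves each pair of pants. Since $\Gamma$ has no loops, it also preserves each boundary circle of each pair of pants. The only orientation-reversing isometry of a pair of pants with this property is the reflection in its seams.

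These reflections agree along $\gamma_e$ exactly when the feet on the two sides coincide, that is, when $u_e\in\frac12\Z$. So $X_u$ has an orientation-reversing isometric involution exactly when $u\in(\frac12\Z)^n$, and the involution is then unique. The quotient of each pair of pants by its reflection is a hexagon as in Section~\ref{sec:graphs}. The two values of $u_e$ modulo $\Z$ give the two bijections between the feet on $\gamma_e$. Thus the $2^n$ real curves on the torus correspond to the gluings $s$ of $\Gamma$. The fixed locus of $\sigma$ is the union of the seams, so it has $b(s)$ ovals.

Finally, $\sigma$ preserves each $\gamma_e$ and reverses orientation, so it reverses each twist flow. That is, $\sigma X_{u+u'}=X_{u-u'}$ for all $u'\in\R^n$. The differential of $\sigma$ at $X_u$ is therefore $-1$ on the tangent space of the twist plane, and it is $+1$ on the tangent space of $T^\sigma$. Both spaces have real dimension $n$, so the intersection is transverse.
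\end{proof}

\subsection{Restriction to the generic point}

\begin{pr}\label{pr:generic}
Let $c\in H^n_{\text{\rm\'et}}(\M_g)$. If $\langle c,[\Gamma]\rangle\neq 0$ for some graph $\Gamma$, then $c$ defines a non-zero cohomological invariant.
\end{pr}

\begin{proof}
Consider the stable curve with rational components and dual graph $\Gamma$. Choose an \'etale map $S\to\overline{\M}_g$ from a smooth connected affine variety, and a point $s\in S$ mapping to this curve. There are analytic coordinates $t_e$ at $s$ in which the boundary is $\prod_et_e=0$ and the monodromy around $t_e=0$ is the Dehn twist about $\gamma_e$. So $c$ has value $\langle c,[\Gamma]\rangle$ on every sufficiently small torus $\{|t_e|=\epsilon_e\}$.

Suppose that $c$ vanishes on the curve over $\C(S)$. Then it vanishes on the open set $\{f\neq 0\}$ for some non-zero regular function $f$ vanishing on the boundary. Choose positive weights $a_e$ that are linearly independent over $\mathbb{Q}$. The Taylor series of $f$ at $s$ has a unique monomial of least weight. For small $\epsilon>0$, this term dominates the sum of all the others on the torus $\{|t_e|=\epsilon^{a_e}\}$. So this torus lies in $\{f\neq 0\}$, and $\langle c,[\Gamma]\rangle=0$.
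\end{proof}

\subsection{Proofs of Theorems~\ref{thm:growth} and~\ref{thm:count}}\label{ssec:proofs}
The first assertion of Theorem~\ref{thm:count} is Proposition~\ref{pr:count}. Let $\Gamma_j$ be the graphs of Proposition~\ref{pr:independent}. The matrix
\[
\big(\langle c_b,[\Gamma_j]\rangle\big)_{1\leq b\leq g+1,\ j}
\]
is the matrix of coefficients of the $P_{\Gamma_j}$, so it has rank $\lfloor (g+1)/3\rfloor$. In particular, the classes $[\Gamma_j]$ are independent, which completes the proof of Theorem~\ref{thm:count}.

By Proposition~\ref{pr:generic}, every linear relation among the invariants defined by the $c_b$ is a relation among the rows of this matrix. This gives the bound in Theorem~\ref{thm:growth}. Since $P_{\Gamma_0}$ has degree $g+1$, we have $\langle c_{g+1},[\Gamma_0]\rangle=1$. So $c_{g+1}$ defines a non-zero invariant. \qed

\section{Abelian varieties}\label{sec:abelian}

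In this section $k$ is algebraically closed and $g\geq 2$.

\subsection{A degenerate abelian variety}
Let $\Lambda=\F_2^g$, and give $V=\Lambda\oplus\Lambda^*$ its standard symplectic form. Let $U=U(\Lambda)$ be the group of symmetric bilinear forms $\beta$ on $\Lambda^*$. Viewing $\beta$ as a map $\Lambda^*\to\Lambda$, we let it act on $V$ by $(x,\xi)\mapsto(x+\beta\xi,\xi)$. This identifies $U$ with the subgroup of $\Sp(V)$ fixing $\Lambda$ pointwise. The characters of $U$ are the quadratic forms $Q\in\Sym^2\Lambda^*$ on $\Lambda$, where a product $\lambda\mu$ sends $\beta$ to $\beta(\lambda,\mu)$.

Let $K=k(s_{ij}:i\leq j)((t))$, and set $q_{ij}=q_{ji}=s_{ij}t^{2\delta_{ij}}$ for $i\leq j$. This matrix is symmetric and its matrix of valuations is positive definite. So the quotient of $\mathbb{G}_m^g$ by the lattice generated by its columns is a principally polarized abelian variety $A$ over $K$; see~\cite{Mumford72} and~\cite[Chapter III]{FC}. The subgroup $\mu_2^g\subset A[2]$ is maximal isotropic and is fixed pointwise by the Galois group, and $K(A[2])=K(\sqrt{s_{ij}}:i\leq j)$. Comparing orders, we may identify $A[2]$ with $V$ so that the Galois group of this extension is $U$.

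A finite $\Sp(V)$-set $\Omega$ defines a finite \'etale cover of the classifying stack of $\Sp(V)$, and hence one of $\A_g$. By Lemma~\ref{lm:multiquadratic} and Proposition~\ref{pr:leading}, it suffices to find $g+2$ such sets for which the functions $Q\mapsto m_Q(\Omega)\bmod 2$ are linearly independent.

\subsection{Two families of covers}
For $0\leq c\leq g$, let $\cI_c$ be the set of isotropic subspaces of $V$ of dimension $c$. For $1\leq c\leq g$, let $\Theta_c$ be the set of pairs $(I,q)$, where $I\in\cI_{c-1}$ and $q$ is an odd refinement on $I^\perp/I$.

Call a subspace of $\Lambda$ \emph{null} for $Q$ if $Q$ vanishes on it. Let $h(Q)$ be the least codimension of a null subspace.

\begin{lm}\label{lm:orbits}
Let $1\leq c\leq g$. If $h(Q)>c$, then $m_Q(\cI_c)=m_Q(\Theta_c)=0$. If $h(Q)=c$, then the following hold.
\begin{enumerate}
\item $m_Q(\cI_c)$ is the number of null subspaces of codimension $c$.
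\item $m_Q(\Theta_c)$ is the number of subspaces $H\subset\Lambda$ of codimension $c-1$ such that $Q|_H$ is a product of two independent linear forms.
\end{enumerate}
\end{lm}

\begin{proof}
We first describe the orbits of $U$ on the odd refinements of $V$. The refinements are
\[
q(x,\xi)=\xi(x)+\ell(x)+\xi(y),\qquad \ell\in\Lambda^*,\ y\in\Lambda,
\]
and $q$ is odd when $\ell(y)=1$. An element $\beta\in U$ fixes $\ell$ and adds to $y$ the vector $\delta(\beta)$ defined by $\xi(\delta(\beta))=\beta(\xi,\xi+\ell)$. The transpose of $\delta$ is the linear map $\xi\mapsto\xi(\xi+\ell)$, whose kernel is $\{0,\ell\}$. So the image of $\delta$ is $\ker\ell$. Hence there is one orbit of odd refinements for each $\ell\neq 0$. The characters vanishing on its stabilizer are the products $\lambda\mu$ with $\lambda+\mu=\ell$.

Next, let $I\subset V$ be isotropic. Put $L=I\cap\Lambda$, and write the projection of $I$ to $\Lambda^*$ as the annihilator $H^\circ$ of a subspace $H\subset\Lambda$. Isotropy gives $L\subset H$. Modulo $L$, the space $I$ is the graph of a linear map $H^\circ\to\Lambda$ whose associated pairing is symmetric on $H^\circ$. Such a map extends to an element of $U$. So the $U$-orbits of isotropic subspaces are indexed by the pairs $L\subset H$, with representatives $I=L\oplus H^\circ$ of dimension $\dim L+\codim H$.

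The stabilizer of this representative is $U_I=\{\beta:\beta(H^\circ,L^\circ)=0\}$. It acts on
\[
I^\perp/I=H/L\oplus(H/L)^*
\]
through a surjection $U_I\to U(H/L)$ with kernel $\{\beta:\beta(L^\circ,L^\circ)=0\}$. A character $Q$ vanishes on this kernel exactly when $Q$ is pulled back from $\Lambda/L$. The induced character of $U(H/L)$ is then $Q|_{H/L}$.

It follows that $m_Q(\cI_c)$ counts the pairs $L\subset H$ with $\dim L+\codim H=c$ such that $Q$ is pulled back from $\Lambda/L$ and $Q|_H=0$. Such a pair gives $h(Q)\leq c-\dim L$, which proves the assertions about $\cI_c$.

Now apply the first paragraph to $H/L$. An orbit counted by $m_Q(\Theta_c)$ consists of a pair with $\dim L+\codim H=c-1$ and a non-zero $\ell\in(H/L)^*$, such that $Q$ is pulled back from $\Lambda/L$ and $Q|_{H/L}=\lambda\mu$ with $\lambda+\mu=\ell$. Again $h(Q)\leq c-\dim L$. If $h(Q)=c$, then $L=0$ and $Q|_H\neq 0$. In that case $\lambda$ and $\mu$ are independent, and unique factorization determines $\ell$.
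\end{proof}

\subsection{Proof of Theorem~\ref{thm:Ag}}
For $e\in\{0,1,2\}$ and $c\geq\max(e,1)$, let $Q_{c,e}$ be the non-singular quadratic form over $\F_2$ of dimension $2c-e$ and Witt index $\nu=c-e$. It is the sum of $\nu$ hyperbolic planes and the form $0$, $x^2$ or $x^2+xy+y^2$ in $e$ variables. When $2c-e\leq g$, pull it back along a surjection from $\Lambda$. Then $h(Q_{c,e})=c$.

Every null subspace of codimension $c$ contains the kernel of this surjection, and so does every subspace counted in Lemma~\ref{lm:orbits}. We may therefore count in the non-singular space. There, the number of null subspaces of dimension $i\leq\nu$ is
\[
\binom{\nu}{i}_{\!2}\ \prod_{a=\nu-i}^{\nu-1}(2^{a+e}+1),
\]
where the first factor is a Gaussian binomial coefficient~\cite[Section 9.4]{BCN}. This number is even when $e=0$ and $i=\nu$, and odd otherwise. Taking $i=\nu$ gives $m_Q(\cI_c)$.

For a subspace $H$ as in Lemma~\ref{lm:orbits}(2), with $Q|_H=\lambda\mu$, the space $M=\ker\lambda\cap\ker\mu$ is null of dimension $\nu-1$. So there is no such $H$ when $\nu=0$. Given $M$, the space $M^\perp/M$ has Witt index $1$ and contains $2^e+1$ null lines. The possible $H/M$ are the planes spanned by two of these lines. Their number is $1$, $3$ or $10$ for $e=0,1,2$. We obtain the following parities.
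\[
\begin{array}{c|ccc}
 & Q_{c,0} & Q_{c,1} & Q_{c,2}\\ \hline
m_Q(\cI_c) & 0 & 1 & 1\\
m_Q(\Theta_c) & 1 & 1\text{ if }c\geq 2,\ \ 0\text{ if }c=1 & 0
\end{array}
\]

We now choose sets and test forms in blocks indexed by $c$.
\begin{itemize}
\item For $c=0$, take the one-point set $\cI_0$ and the form $0$.
\item For $1\leq c\leq g/2$, take $\cI_c,\Theta_c$ and the forms $Q_{c,0},Q_{c,1}$.
\item If $g$ is even, take also $\cI_c$ and $Q_{c,2}$ for $c=g/2+1$.
\item If $g$ is odd, take also $\cI_c,\Theta_c$ and $Q_{c,1},Q_{c,2}$ for $c=(g+1)/2$.
\end{itemize}
This gives $g+2$ sets and $g+2$ forms. The matrix $(m_Q(\Omega))$ is block triangular by Lemma~\ref{lm:orbits}, and the table shows that its diagonal blocks are invertible modulo $2$. \qed

\section{Examples}\label{sec:examples}

\begin{ex}
In genus $2$, the odd theta characteristics are the six Weierstrass points. The invariant of Theorem~\ref{thm:exist} has degree $1$ and is their discriminant.
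\end{ex}

\begin{ex}
In genus $3$, we have $P_{K_4}=r_{K_4}P_\theta=N^4+N^3$. So the real curves with three ovals and those with four ovals each define a non-zero invariant of degree $6$. This is the largest degree occurring in~\cite{DL}, and it is the degree of Looijenga's class~\cite{Looijenga}.
\end{ex}

\begin{ex}\label{ex:genus4}
Let $k=\C$ and $g\geq 4$. As recalled in the introduction, $\M_g$ has no non-zero invariants of degree $1$ or $2$. By Proposition~\ref{pr:leading}, the trace form of every finite \'etale cover of $\M_g$ of even degree therefore lies in $I^3$. The Stiefel--Whitney classes of positive degree of a form in $I^3$ vanish when $-1$ is a square, so they cannot detect the class $w$ of Section~\ref{sec:theta}. The same vanishing of low degree invariants shows that the invariant of Theorem~\ref{thm:exist} has degree exactly $3$ when $g=4$.
\end{ex}

\end{document}
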